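\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Roman{mainthm}}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Fdiv}{\mathrm{Fdiv}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\bar{\mathbb{F}}_p}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\HOM}{\mathcal{H}om}
\newcommand{\piN}{\pi_1^{\mathrm{N},\textup{\'et}}}

\begin{document}

\title[An elementary proof of the Sun--Zhang theorems]
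{An elementary proof of the Sun--Zhang theorems on $F$-divided sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sun and Zhang proved that, for smooth projective varieties in characteristic
$p$, pullback of $F$-divided sheaves is fully faithful along a morphism which is
surjective on \'etale fundamental groups, and is an equivalence along a
surjective morphism which is bijective on them. We derive both theorems from one
statement about global sections. The proof uses no semistability, no moduli
spaces and no purity theorem. We also give a short elementary proof of the
theorem of Hrushovski on which the earlier arguments rest, so that the Weil
conjectures are no longer needed.
\end{abstract}

\maketitle

\section*{Introduction}

The topological fundamental group of a complex variety is finitely generated,
and algebraic covers see only its profinite completion. For the purpose of
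comparing local systems, nothing is lost in this way.

\begin{thm*}[Grothendieck \cite{Gro70}, Malcev \cite{Mal40}]
If a homomorphism of finitely generated groups becomes surjective
\textup{(}resp.\ bijective\textup{)} after profinite completion, then restriction
of finite-dimensional representations along it is fully faithful
\textup{(}resp.\ an equivalence\textup{)}.
\end{thm*}

In characteristic $p>0$ the role of local systems is played by $F$-divided
sheaves. Let $k$ be a perfect field of characteristic $p$, let $X,Y$ be smooth
projective geometrically connected $k$-varieties, and let $f\colon Y\to X$ be a
morphism. Let $\xi'\in Y(k)$ and $\xi=f(\xi')$, and write $\piN$ for the maximal
pro-\'etale quotient of Nori's fundamental group scheme. We give a new proof of
the two main results of \cite{SZ25}.

\begin{mainthm}[Sun--Zhang; cf.~\S\ref{ss:ff}]\label{ThmI}
If $\piN(Y,\xi')\to\piN(X,\xi)$ is surjective, then
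$f^*\colon\Fdiv(X)\to\Fdiv(Y)$ is fully faithful.
\end{mainthm}

\begin{mainthm}[Sun--Zhang; cf.~\S\ref{ss:es}]\label{ThmII}
If $f$ is surjective and $\piN(Y,\xi')\to\piN(X,\xi)$ is an isomorphism, then
$f^*\colon\Fdiv(X)\to\Fdiv(Y)$ is an equivalence. In other words, the map of
Tannaka groups $\pi_1^{\Fdiv}(Y,\xi')\to\pi_1^{\Fdiv}(X,\xi)$ is an isomorphism.
\end{mainthm}

The case $X=\Spec(k)$ of Theorem \ref{ThmII} is Gieseker's conjecture, proved by
Esnault and Mehta \cite{EM10}. We do not assume it, so it is reproved here.

\medskip
\textbf{Methodology.}
Consider morphisms $T\to Z\to W$ of connected projective schemes, with $W$ smooth,
such that $\pi_1(T)$ and $\pi_1(Z)$ have the same image in $\pi_1(W)$.
Proposition \ref{comparison} says that an $F$-divided sheaf on $W$ then has the
same sections over $Z$ as over $T$.
\begin{itemize}
\item Theorem \ref{ThmI} is the case $Y\to X=X$.
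\item For Theorem \ref{ThmII} we take $Y\to Y\times_XY\to Y\times_kY$. The
identity of any $E'\in\Fdiv(Y)$ then extends from the diagonal to a descent
datum, and flat descent finishes the proof. We never have to lift bundles one at
a time, to filter $E'$, or to show that $f$ stays injective on $\pi_1$ after
specialization.
\end{itemize}
As in \cite{EM10}, the proposition is proved by placing the terms of an
$F$-divided sheaf in a family of finite type and finding a Frobenius periodic
member of that family. In \cite{EM10} and \cite{SZ25} these two steps rest on two
deep theorems, and we replace both by direct arguments with the Cartier operator.
\begin{itemize}
\item In place of the boundedness of semistable sheaves \cite{Lan04} and the
moduli spaces built on it, we use Lemma \ref{bounded}, a consequence of Serre
vanishing.
\item Hrushovski's theorem on correspondences \cite{Hru04} is proved in
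\S\ref{s:Fp}. It comes down to the identity
$\operatorname{tr}(\alpha\beta)=\operatorname{tr}(\beta\alpha)$. A reader who
prefers to quote Theorem \ref{Hrushovski} may skip the rest of that section.
\end{itemize}
Beyond foundational algebraic geometry and the basic theory of the fundamental
group, we quote only the Lange--Stuhler lemma.

\medskip
\textbf{Existing literature.}
The use of periodic bundles and specialization is due to Esnault--Mehta
\cite{EM10}. It was extended to morphisms that are trivial on $\pi_1$ by
Esnault--Srinivas \cite{ES17} and Sun \cite{Sun19}. The idea of comparing spaces
of homomorphisms in a family comes from the proof of Theorem \ref{ThmI} in
\cite{SZ25}. Biswas--Kumar--Parameswaran \cite{BKP25} treated finite generically
smooth $f$.

The closest later work is Langer's \cite{Lan25}. For surjective $f$ over $k=\bar k$
he simplifies the proof of Theorem \ref{ThmII}. He also allows $Y$ to be normal
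and proves a faithful flatness statement; we do not treat these refinements. His
proof combines a descent theorem for fibrations with \cite{BKP25}, and it depends
on Sun's representation spaces, on Zariski--Nagata purity and on Hrushovski's
theorem. That descent data for $F$-divided sheaves are effective for all
$h$-coverings is a theorem of Bhatt (see \cite[\S2]{LZ25}). We check the easy case
that we need directly.

Varshavsky's geometric proof \cite{Var18} of Hrushovski's theorem uses alterations
and Deligne's theorem on weights. Borisov--Sapir \cite{BS05} gave an elementary
argument for polynomial self-maps of affine space. Our proof borrows from
Anderson \cite{And00} the observation that Cartier operators contract degrees and
therefore have traces; we are not aware of an earlier proof of Hrushovski's
theorem along these lines. The global generation argument in Lemma \ref{bounded}
is familiar from work on Fujita's conjecture, see Keeler \cite{Kee08}. For another
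direct approach to boundedness see Yi \cite[Prop.~3.1]{Yi25}.

\section*{Notation and Conventions}
\begin{enumerate}[label=(\arabic*)]
\item The field $k$ is perfect of characteristic $p>0$. The letter $F$ denotes
the absolute Frobenius, which commutes with all morphisms of $\F_p$-schemes.
\item For a geometrically connected $k$-scheme $Z$ we write $\pi_1(Z)$ for the
\emph{geometric} \'etale fundamental group. Base points are chosen compatibly with
the morphisms at hand and are omitted.
\item If $V$ is a sheaf on $W$ and $g\colon Z\to W$ is a given morphism, we write
$H^0(Z,V)$ for $H^0(Z,g^*V)$. Subscripts, as in $W_P$ or $\sV_a$, denote base
change.
\end{enumerate}

\section{Preliminaries}

\subsection{The \'etale fundamental group}\label{ss:pi1}
We use three standard facts.
\begin{enumerate}[label=(\alph*)]
\item The base change of $\piN(X,\xi)$ to $\bar k$ is the profinite group
$\pi_1(X)$ (cf.~\cite[Ch.~II, Prop.~5]{Nor82}). So the hypotheses of Theorems
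\ref{ThmI} and \ref{ThmII} say that $\pi_1(Y)\to\pi_1(X)$ is surjective, resp.\
bijective.
\item $\pi_1(Y\times_kY)=\pi_1(Y)\times\pi_1(Y)$ \cite[X, 1.7]{SGA1}.
\item Let $S$ be an integral Noetherian scheme, $\eta$ a geometric generic point
and $s$ any geometric point. For flat proper pointed $S$-schemes $Z_S$ with
geometrically reduced and connected fibers, there are \emph{surjective}
specialization maps $\pi_1(Z_\eta)\to\pi_1(Z_s)$, functorial in $Z_S$
\cite[X, 1.8 and 2.4]{SGA1}.
\end{enumerate}

For finite separable maps and $m=2$, the next lemma is in \cite[Thm.~2.4]{BDP22}.

\begin{lem}\label{connected}
Let $f\colon Y\to X$ be a surjective morphism of normal projective varieties over
$k=\bar k$ which is surjective on $\pi_1$. Then the $m$-fold fiber product
$Y^{[m]}=Y\times_X\dots\times_XY$ is connected for all $m\geq1$.
\end{lem}

\begin{proof}
Let $Y_0$ be the normalization of $X$ in the separable algebraic closure of $k(X)$
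in $k(Y)$. By Stein factorization, $Y\to Y_0$ is proper and surjective with
geometrically connected fibers, and hence so is $Y^{[m]}\to Y_0^{[m]}$. We may
therefore assume that $f$ is finite and separable. Passing to a Galois closure
$\rho\colon\tilde Y\to Y$, write $X=\tilde Y/G$ and $Y=\tilde Y/H$.

The elements of $G$ that fix some closed point of $\tilde Y$ generate a normal
subgroup $I$, and $G/I$ acts freely on $\tilde Y/I$. So $\tilde Y/HI\to X$ is a
connected \'etale cover through which $f$ factors. By hypothesis it is trivial,
that is, $G=HI$. As $G$ is transitive on the fibers of $\tilde Y\to X$, it follows
that $Y^{[m]}$ is covered by the irreducible closed sets
\[
Y_g=\{(\rho(g_1y),\dots,\rho(g_my))\mid y\in\tilde Y\},\qquad g\in I^m.
\]
If $\gamma$ has a fixed point and $g'$ is obtained from $g$ by replacing one $g_i$
with $g_i\gamma$, then $Y_g$ meets $Y_{g'}$. Any two elements of $I^m$ are joined
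by a chain of such moves.
\end{proof}

\subsection{Periodic bundles}
A vector bundle $V$ is \emph{periodic} if $F^{m*}V\cong V$ for some $m\geq1$. The
Lange--Stuhler lemma \cite[Satz~1.4]{LS77} says that a periodic bundle is
trivialized by a finite \'etale cover.

\begin{lem}\label{periodic sections}
Let $T\to Z\to W$ be morphisms of connected reduced projective schemes over an
algebraically closed field, such that $\pi_1(T)$ and $\pi_1(Z)$ have the same
image in $\pi_1(W)$. Then $H^0(Z,V)\to H^0(T,V)$ is bijective for every periodic
bundle $V$ on $W$.
\end{lem}

\begin{proof}
Let $W'\to W$ be an \'etale Galois cover, with group $G$, which trivializes $V$.
Let $T'$ and $Z'$ be its pullbacks to $T$ and $Z$. Their connected components
correspond to the orbits of $\pi_1(T)$ and $\pi_1(Z)$ on a fiber of $W'\to W$, so
$\pi_0(T')=\pi_0(Z')$. As $T'$ and $Z'$ are reduced and proper and $V$ is trivial
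on them, $H^0(Z',V)\to H^0(T',V)$ is bijective. Now take $G$-invariants.
\end{proof}

\subsection{$F$-divided sheaves}
Let $Z$ be a $k$-scheme of finite type. An object $E$ of $\Fdiv(Z)$ is a sequence
$(E_n)_{n\geq0}$ of coherent sheaves with isomorphisms $F^*E_{n+1}\cong E_n$, and
a morphism is a compatible sequence of $\sO_Z$-linear maps. Each $E_n$ is locally
free: in a local ring its Fitting ideals are $p^j$-th Frobenius powers for all
$j$, so they equal $(0)$ or $(1)$ by Krull's intersection theorem. Pullbacks,
duals and $\HOM$ are formed termwise. Put
\[
\Gamma(Z,E)=\varprojlim_n H^0(Z,E_n),
\]
with transition maps $s\mapsto F^*s$. Then
$\Hom(E,E')=\Gamma(Z,\HOM(E,E'))$. The following facts are well known
(cf.~\cite{Gie75,dS07,Kin15}).

\begin{lem}\label{basic}
Let $E\in\Fdiv(Z)$.
\begin{enumerate}[label={\rm(\arabic*)}]
\item $\Gamma(Z,E)=\Gamma(Z_{\rm red},E)$.
\item If $Z$ is connected, an element $(s_n)\in\Gamma(Z,E)$ such that $s_0$
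vanishes at one point is zero.
\item If $Z$ is smooth and $U\subseteq Z$ is dense and open, then
$\Gamma(Z,E)=\Gamma(U,E)$.
\item If moreover $Z\setminus U$ has codimension $\geq2$, then every object of
$\Fdiv(U)$ extends to $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For large $e$ the map $F^e\colon Z\to Z$ factors through $Z_{\rm red}$. This
gives maps $H^0(Z_{\rm red},E_{n+e})\to H^0(Z,E_n)$, which in the limit are inverse
to restriction.

(2) All $s_n$ have the same zero set. At a point $z$ of this closed set,
$s_n=F^{j*}s_{n+j}$ lies in $\mathfrak m_z^{p^j}E_{n,z}$ for all $j$, so $s_n=0$
near $z$. The zero set is therefore open, hence all of $Z$, and $s_n=0$.

(3) We may assume $Z$ connected. Let $0\neq(s_n)\in\Gamma(U,E)$ and let $D$ be a
prime divisor of $Z$. The integer $\ord_D(s_n)=p^j\ord_D(s_{n+j})$ is divisible by
all $p^j$, so it is zero. Thus $s_n$ extends to $Z$.

(4) Let $(G_n)\in\Fdiv(U)$ and let $\iota\colon U\to Z$ be the inclusion. The
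sheaves $\iota_*G_n$ are coherent by the assumption on the codimension. As $F$ is
flat on $Z$, we have $F^*\iota_*G_{n+1}=\iota_*F^*G_{n+1}\cong\iota_*G_n$.
\end{proof}

\subsection{Boundedness}
The terms of an $F$-divided sheaf can be described by matrices of fixed size with
entries in a fixed finite-dimensional space.

\begin{lem}\label{bounded}
Let $W$ be a smooth projective variety of dimension $d$ over $k=\bar k$, with
canonical bundle $\omega$ and a very ample bundle $\sO(1)$. Put $L=\omega(d+1)$.
If $E\in\Fdiv(W)$ has rank $r$, then for $n\gg0$ the bundle $E_n$ is the image of
a map
\[
(L^{-1})^{\oplus(r+d)}\longrightarrow L^{\oplus(r+d)}
\]
which has rank $r$ at every point.
\end{lem}

\begin{proof}
The iterated Cartier operator $F^n_*\omega\to\omega$ is surjective. Tensoring with
$E_n$ shows that $\omega\otimes E_n$ is a quotient of
$\mathcal G=F^n_*(\omega\otimes E_0)$. For $n\gg0$ and $1\leq i\leq d$, Serre
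vanishing gives
\[
H^i\bigl(W,\mathcal G(d+1-i)\bigr)
=H^i\bigl(W,\omega\otimes E_0(p^n(d+1-i))\bigr)=0.
\]
By Castelnuovo--Mumford regularity \cite[Lecture~14]{Mum66}, $\mathcal G(d+1)$ is
globally generated. Hence so is $E_n\otimes L$, and by a dimension count $r+d$
general sections generate it. The same holds for $E_n^\vee\otimes L$. So $E_n$ is
a quotient of $(L^{-1})^{\oplus(r+d)}$ and a subbundle of $L^{\oplus(r+d)}$.
\end{proof}

\section{Correspondences over $\Fb$}\label{s:Fp}

In this section we prove the following theorem
(\cite[Cor.~1.2]{Hru04}, \cite[Thm.~0.1]{Var18}). We write $\phi$ for the action
of the automorphism $x\mapsto x^q$ of $\Fb$ on $\Fb$-points.

\begin{thm}[Hrushovski]\label{Hrushovski}
Let $u,v\colon C\to N$ be dominant morphisms of geometrically integral
$\F_q$-schemes of finite type. For every $n\gg0$ there is $z\in C(\Fb)$ with
$v(z)=\phi^n(u(z))$.
\end{thm}

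\subsection{Cartier operators}\label{ss:cartier}
Let $B$ be a geometrically integral $\F_q$-algebra which is \'etale over a
polynomial ring $\F_q[t_1,\dots,t_m]$. Fix a finite set of generators of $B$ over
$\F_q$. Let $\deg b\geq0$ be the least degree of a polynomial in these generators
which represents $b$.

An additive map $\theta\colon B\to B$ is \emph{$q^{-e}$-linear} if
$\theta(a^{q^e}b)=a\theta(b)$ for all $a,b$. Such a map is $\F_q$-linear, and there
is a constant $c_\theta\geq 0$ with
\begin{equation}\label{contract}
\deg\theta(b)\leq q^{-e}\deg b+c_\theta\qquad(b\in B).
\end{equation}
Indeed, every monomial is the $q^e$-th power of a monomial times one of the
finitely many monomials with all exponents $<q^e$.

Since $B$ is \'etale over $\F_q[t_1,\dots,t_m]$, each $b\in B$ is uniquely of the
form $\sum_\alpha b_\alpha^q\,t^\alpha$, with $\alpha\in\{0,\dots,q-1\}^m$ and
$b_\alpha\in B$. The \emph{Cartier operator} $\kappa(b)=b_{(q-1,\dots,q-1)}$ is
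$q^{-1}$-linear. Expanding the product shows that
\begin{equation}\label{one}
\kappa\bigl((y_1\cdots y_m)^{q-1}\bigr)=1
\qquad\text{if each $y_i-t_i$ is a $q$-th power in $B$.}
\end{equation}

\begin{lem}\label{division}
Let $y_1,\dots,y_m$ be as in \eqref{one}, let $d\leq m$, and let $b$ lie in the
ideal $(y_1,\dots,y_d)$. Put $\delta=\deg b+\sum_{j=1}^m\deg y_j$. Then
$b=\sum_{i=1}^d b_iy_i$ with $\deg b_i\leq\delta+2c_\kappa$.
\end{lem}

\begin{proof}
Write $b=\sum_{i\leq d} b_iy_i$ with $D=\max\deg b_i$ minimal. By \eqref{one},
\[
b=\kappa\bigl(b\cdot(by_1\cdots y_m)^{q-1}\bigr)
=\sum_{i\leq d}y_i\,\kappa\Bigl(b_i\cdot\bigl(b\prod_{j\neq i}y_j\bigr)^{q-1}\Bigr).
\]
Minimality and \eqref{contract} give $D\leq(D+(q-1)\delta)/q+c_\kappa$, whence
$D\leq\delta+2c_\kappa$.
\end{proof}

\begin{lem}\label{interpolation}
There is a constant $c_1$ with the following property. Let $\ell\colon V\to\F_q$
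be a linear form on a finite-dimensional subspace $V\subseteq B$. Then for all
$n\gg0$ there is a $q^{-n}$-linear map $\theta\colon B\to B$ with
\[
\theta|_V=\ell\qquad\text{and}\qquad\deg\theta(b)\leq q^{-n}\deg b+c_1\quad(b\in B).
\]
\end{lem}

The point is that $c_1$ does not depend on $V$ or $\ell$.

\begin{proof}
Put $\bar B=B\otimes_{\F_q}\Fb$ and $\bar V=V\otimes_{\F_q}\Fb$. Consider the pairs
$(\mathfrak m,[w])$, where $\mathfrak m\subset\bar B$ is a maximal ideal and $[w]$
is a line in $\bar V$, such that $w\in\mathfrak m^j$. They form a closed subset of
$\Spec(\bar B)\times\mathbb P(\bar V)$, defined by the vanishing of a jet. These
subsets decrease with $j$, and their intersection is empty because $\bar B$ is a
domain. So one of them is empty: there is $e\geq 1$ such that
$\bar V\to\bar B/\mathfrak m^{q^e}$ is injective for all $\mathfrak m$.

Let $B_e$ denote $B$ with the $B$-module structure $a\cdot b=a^{q^e}b$; it is free
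of finite rank. Its fiber at a point $z\colon B\to\Fb$ is the quotient of $\bar B$
by the elements $(a-z(a)^{1/q^e})^{q^e}$, $a\in B$, and these lie in
$\mathfrak m^{q^e}$ for one maximal ideal $\mathfrak m$. Hence the $B$-linear map
$B\otimes_{\F_q}V\to B_e$ is injective on all closed fibers, so it has a left
inverse. Composing this with $1\otimes\ell$ gives a $q^{-e}$-linear map
$\theta_0\colon B\to B$ with $\theta_0|_V=\ell$.

The map $\Lambda(b)=\kappa((t_1\cdots t_m)^{q-1}b)$ is $q^{-1}$-linear and is the
identity on $\F_q$. So $\theta=\Lambda^{n-e}\circ\theta_0$ is $q^{-n}$-linear and
extends $\ell$. Iterating \eqref{contract} gives
\[
\deg\theta(b)\leq q^{-n}\deg b+q^{e-n}c_{\theta_0}+2c_\Lambda,
\]
and we may take $c_1=2c_\Lambda+1$.
\end{proof}

\subsection{The trace argument}

\begin{proof}[Proof of Theorem \ref{Hrushovski}]
\textbf{Coordinates.}
After shrinking, $N=\Spec(A)$ and $C=\Spec(B)$, with $A$ \'etale over
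$\F_q[t_1,\dots,t_d]$. View $A$ as a subring of $B$ by means of $v$, and let
$\tau\colon A\to B$ be the injection given by $u$. Put $Q=q^n$. We must show that,
for $n\gg0$, the ideal
\[
\mathfrak a_n=\bigl(a-\tau(a)^Q\mid a\in A\bigr)\subseteq B
\]
is proper. Extend $t_1,\dots,t_d$ to a transcendence basis $t_1,\dots,t_m\in B$.
For some $e$, all $q^e$-th powers in $B$ are separable over $\F_q(t_1,\dots,t_m)$.
Replace $B$ by its subring generated by $A$, the $t_i$ and these powers, and
replace $\tau$ by $a\mapsto\tau(a)^{q^e}$. This does not change the $\Fb$-points,
and it only shifts $n$ by $e$. After inverting an element, $B$ is then \'etale over
$\F_q[t_1,\dots,t_m]$, as in \S\ref{ss:cartier}.

\smallskip\noindent
\textbf{A relation of small degree.}
The diagonal is open and closed in $N\times_{\mathbb A^d}N$. Lift its idempotent to
an element $\epsilon=\sum_ja_j\otimes a_j'$ of $A\otimes_{\F_q}A$. Then
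$\sum_ja_ja_j'=1$, and for every $a\in A$ the product
$\epsilon\cdot(1\otimes a-a\otimes1)$ lies in the ideal generated by the
$1\otimes t_i-t_i\otimes1$, $i\leq d$.

Put $y_i=t_i-\tau(t_i)^Q$ for $i\leq d$ and $y_i=t_i$ for $i>d$. Applying the
homomorphism $a\otimes a'\mapsto\tau(a)^Qa'$, we see that $\sum_j\tau(a_j)^Qa_j'$
multiplies $\mathfrak a_n$ into $(y_1,\dots,y_d)$. So whenever $\mathfrak a_n=B$,
Lemma \ref{division} gives a relation
\begin{equation}\label{relation}
\sum_j\tau(a_j)^Qa_j'=\sum_{i\leq d}b_i\bigl(t_i-\tau(t_i)^Q\bigr),
\qquad\deg b_i\leq c_2Q,
\end{equation}
where the constant $c_2$ does not depend on $n$.

\smallskip\noindent
\textbf{Choices independent of $n$.}
Through $\tau$, the field $\Frac(B)$ is a vector space over $\Frac(A)$. So there is
an additive map $\lambda\colon B\to\Frac(A)$ with $\lambda(\tau(a)b)=a\lambda(b)$
and $h:=\lambda(1)\neq0$. Multiplying $\lambda$ by a common denominator, we may
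assume that the finite-dimensional $\F_q$-space
\[
M=\{\lambda(b)\mid\deg b\leq c_1+c_2+1\}
\]
is contained in $A$. Note that $h\in M$. Define finite-dimensional subspaces of $A$
by
\[
V=M+\sum_{i\leq d}t_iM+\sum_ja_jM,\qquad V'=V+\sum_{i\leq d}t_iV+\sum_ja_j'V,
\]
and choose a linear form $\ell\colon V'\to\F_q$ with $\ell(h)=1$.

\smallskip\noindent
\textbf{Conclusion.}
Let $n$ be so large that all elements of $V'$ have degree $\leq Q$ and that Lemma
\ref{interpolation} provides a map $\theta$ for $(V',\ell)$. Suppose that
$\mathfrak a_n=B$, and put $\Theta_i(a)=\lambda\theta(b_ia)$. For $a\in V'$ we have
$\deg\theta(b_ia)\leq c_2+1+c_1$, so $\Theta_i(V')\subseteq M$.

Multiply \eqref{relation} by $a\in V$ and apply $\lambda\theta$. Since
$\lambda\theta(\tau(x)^Qb)=x\,\lambda\theta(b)$ for $x\in A$ and $b\in B$, we get
\[
\sum_j\ell(a_j'a)\,a_jh=\sum_{i\leq d}\bigl(\Theta_i(t_ia)-t_i\Theta_i(a)\bigr).
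\]
As a function of $a$, each term is an endomorphism of $V$. The left side has trace
$\sum_j\ell(a_j'a_jh)=\ell(h)=1$. On the right, $a\mapsto\Theta_i(t_ia)$ takes
values in $M$, so its trace is that of
$M\xrightarrow{t_i}V\xrightarrow{\Theta_i}M$. This equals the trace of
$V\xrightarrow{\Theta_i}M\xrightarrow{t_i}V$. So the right side has trace $0$, a
contradiction.
\end{proof}

\section{Over a perfect field}

\subsection{Periodic members of a family}
In this subsection $k=\bar k$. Let $S=\Spec(R)$, where $R\subseteq k$ is a finitely
generated $\F_p$-algebra. Let $W_S$ be a smooth projective $S$-scheme, let
$W=W_S\times_Sk$, and let $E\in\Fdiv(W)$.

\begin{lem}\label{periodic member}
Let $P$ be an $S$-scheme of finite type and $\sV$ a vector bundle on $W_P$. Suppose
that for every $n\gg0$ there is an $S$-morphism $a_n\colon\Spec(k)\to P$ with
$\sV_{a_n}\cong E_n$. Then $\sV_a$ is periodic for some $a\in P(\Fb)$.
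\end{lem}

\begin{proof}
Call a set of natural numbers \emph{large} if it has positive upper density. If a
finite union of sets is large, then so is one of them. Using $\Fb\subseteq k$,
view the $a_n$ as points of $P\otimes_{\F_p}\Fb$. Choose a minimal closed subset
$N$ of this scheme such that $\Sigma=\{n\mid a_n\in N\}$ is large. Then $N$ is
irreducible. For some $m\geq1$ the set $\Sigma'=\{n\mid n,n+m\in\Sigma\}$ is large.
Otherwise the translates of $\Sigma$ would be disjoint up to sets of density zero,
and a finite union of them would have upper density $>1$.

Let $I$ be the Isom scheme of triples $(a,b,\iota)$, where $(a,b)\in P\times_SP$
and $\iota\colon F^{m*}\sV_a\cong\sV_b$. Here $F^{m*}\sV_a$ is the fiber at $a$ of
the bundle $F^{m*}\sV$, so $I$ exists and is of finite type over $\F_p$
\cite[7.7.8]{EGA3}. Let $u,v\colon I\to P$ be the two projections. Each
$n\in\Sigma'$ gives a point $z_n=(a_{n+m},a_n,\iota_n)$ of the closed subset
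$u^{-1}(N)\cap v^{-1}(N)$ of $I\otimes_{\F_p}\Fb$. Some irreducible component $C$
of this subset contains $z_n$ for a large set of $n$. By the minimality of $N$,
both $u,v\colon C\to N$ are dominant.

The reduced subschemes $C$ and $N$ are defined over some $\F_q$. By Theorem
\ref{Hrushovski} there is a point $z=(a,\psi a,\iota)\in I(\Fb)$, where $\psi$ is a
power of $\phi$. Its conjugates $\psi^jz\in I(\Fb)$ show that all $\psi^ja$ lie
over the same point of $S(\Fb)$, and that
\[
F^{m*}\sV_{\psi^ja}\cong\sV_{\psi^{j+1}a}\qquad(j\geq0).
\]
For some $j\geq1$ we have $\psi^ja=a$, and then $F^{mj*}\sV_a\cong\sV_a$.
\end{proof}

\subsection{Comparison of sections}
We can now pass from periodic bundles to $F$-divided sheaves.

\begin{prop}\label{comparison}
Let $T\to Z\to W$ be morphisms of geometrically connected projective schemes over
a perfect field $k$, with $W$ smooth. Suppose that $\pi_1(T)$ and $\pi_1(Z)$ have
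the same image in $\pi_1(W)$. Then $\Gamma(Z,E)\to\Gamma(T,E)$ is bijective for
every $E\in\Fdiv(W)$.
\end{prop}

\begin{proof}
By Lemma \ref{basic}(1) we may assume that $T$ and $Z$ are reduced, hence
geometrically reduced. It suffices to show that
\begin{equation}\label{restriction}
H^0(Z,E_n)\longrightarrow H^0(T,E_n)
\end{equation}
is bijective for infinitely many $n$. This can be checked after a field extension,
so let $k=\bar k$. Suppose that \eqref{restriction} fails to be bijective for all
$n\gg0$. Let $r$, $d$ and $L$ be as in Lemma \ref{bounded}.

\smallskip\noindent
\textbf{The model.}
Spread out $T\to Z\to W$, the base point of $T$, the bundle $L$ and a basis of
$H^0(W,L^{\otimes2})$ over $S=\Spec(R)$, with $R\subseteq k$ finitely generated
over $\F_p$. After shrinking $S$, the models $T_S,Z_S,W_S$ are flat and projective
with geometrically reduced and connected fibers, and $W_S$ is smooth. Let
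$s\in S(\Fb)$. By \S\ref{ss:pi1}(c), the images of $\pi_1(T_s)$ and $\pi_1(Z_s)$ in
$\pi_1(W_s)$ are those of $\pi_1(T)$ and $\pi_1(Z)$, so they are equal.

\smallskip\noindent
\textbf{The family.}
The square matrices of size $r+d$ whose entries are linear combinations of the
chosen sections form an affine space over $S$. It parametrizes a family of maps
$\mu\colon(L^{-1})^{\oplus(r+d)}\to L^{\oplus(r+d)}$. The points $a$ such that
$\mu$ has rank $r$ everywhere on $W_a$ form a constructible set. Partition this
set into finitely many reduced locally closed subschemes, and let $P$ be their
disjoint union. On the reduced scheme $W_P$ the map $\mu$ has constant rank, so
its image $\sV$ is a subbundle whose formation commutes with base change. By Lemma
\ref{bounded}, $(P,\sV)$ satisfies the hypothesis of Lemma \ref{periodic member}.

By generic base change and Noetherian induction, we can refine the partition so
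that on each piece the direct images of $\sV$ from $Z_P$ and from $T_P$ are locally
free and commute with base change, and the map between them has constant rank. On
each piece, the map
\begin{equation}\label{fiber}
H^0(Z_a,\sV_a)\longrightarrow H^0(T_a,\sV_a)
\end{equation}
is then bijective either for all geometric points $a$ or for none.

\smallskip\noindent
\textbf{Conclusion.}
Discard the pieces of the first kind. By our supposition, the hypothesis of Lemma
\ref{periodic member} still holds. So there is an $\Fb$-point $a$ for which $\sV_a$
is periodic and \eqref{fiber} is not bijective. This contradicts Lemma
\ref{periodic sections}.
\end{proof}

\subsection{Full faithfulness}\label{ss:ff}

\begin{proof}[Proof of Theorem \ref{ThmI}]
Given $E,E'\in\Fdiv(X)$, apply Proposition \ref{comparison} to $\HOM(E,E')$, with
$T=Y$ and $Z=W=X$.
\end{proof}

\subsection{Essential surjectivity}\label{ss:es}

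\begin{proof}[Proof of Theorem \ref{ThmII}]
By Theorem \ref{ThmI}, it remains to show that every $E'\in\Fdiv(Y)$ comes from
$X$.

\smallskip\noindent
\textbf{The descent datum.}
Consider
\[
T=Y\xrightarrow{\ \Delta\ }Z=Y\times_XY\longrightarrow W=Y\times_kY.
\]
By Lemma \ref{connected}, $Z$ is geometrically connected. We have $fp_1=fp_2$ on
$Z$, and $f$ is injective on $\pi_1$. So the image of $\pi_1(Z)$ in
$\pi_1(W)=\pi_1(Y)\times\pi_1(Y)$ lies in the diagonal subgroup, which is the image
of $\pi_1(T)$. Proposition \ref{comparison}, applied to $\HOM(p_1^*E',p_2^*E')$,
yields a morphism
\[
\alpha\colon p_1^*E'\longrightarrow p_2^*E'\quad\text{in }\Fdiv(Y\times_XY),
\qquad\Delta^*\alpha=\mathrm{id}.
\]
The scheme $Y\times_XY\times_XY$ is connected by Lemma \ref{connected}, and
$p_{23}^*\alpha\circ p_{12}^*\alpha-p_{13}^*\alpha$ vanishes on its diagonal. By
Lemma \ref{basic}(2), $\alpha$ satisfies the cocycle condition. Pulling this
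condition back along $(y_1,y_2)\mapsto(y_1,y_2,y_1)$ shows that $\alpha$ is
invertible. Thus $\alpha$ equips the bundles $E_n'$ with descent data, and the
isomorphisms $F^*E'_{n+1}\cong E_n'$ respect them.

\smallskip\noindent
\textbf{Effectivity.}
The local rings of $X$ in codimension $\leq1$ are fields or discrete valuation
rings, and $Y$ is integral and dominates $X$. So $f$ is flat over these points. As
$f$ is proper and surjective, it is faithfully flat over an open set $U\subseteq X$
whose complement has codimension $\geq2$. By flat descent, $E'|_{f^{-1}(U)}$ is the
pullback of an object of $\Fdiv(U)$. By Lemma \ref{basic}(4), this object extends
to some $E\in\Fdiv(X)$. By Lemma \ref{basic}(3), the isomorphism $f^*E\cong E'$
over $f^{-1}(U)$ and its inverse both extend to $Y$. Hence $f^*E\cong E'$.
\end{proof}

\end{document}
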